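\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\St}{\mathbb{S}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
For every $0\le h<\frac13$ and every dimension $d\ge2$ we construct periodic $C^h$ solutions of the incompressible Euler equations which lose kinetic energy and are smooth outside a set of times of dimension $\frac{2h}{1-h}$, the least possible. Their structure functions have exactly the exponents of the $\beta$-model of intermittency. As a consequence, the threshold for energy conservation in $L^p_tC^\sigma_x$ is $\sigma=\max\{\frac13,\frac1p\}$ for every $p$.
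\end{abstract}

\title[Intermittent Euler flows]{Intermittent Euler flows with minimal singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Throughout the paper $d\ge2$, $\T^d=\R^d/(2\pi\Z)^d$, and $C^h$ is the space of H\"older continuous functions with exponent $h$ (of continuous functions if $h=0$). We study the incompressible Euler equations
\begin{equation}\label{e:Euler}
\left\{\begin{array}{l}
\partial_t v+\div(v\otimes v)+\nabla\pi=0\\[2pt]
\div v=0 .
\end{array}\right.
\end{equation}
A weak solution is a square integrable, divergence-free field $v$ which satisfies the first equation when tested against smooth divergence-free fields. Our main result is the following.

\begin{theorem}\label{t:main}
Let $0\le h<\frac13$, and let $u^-,u^+$ be two real analytic solutions of \eqref{e:Euler} on $\T^d\times[0,1]$ with zero spatial average. Then there are a weak solution $v\in C^h(\T^d\times[0,1])$ and a compact set $B\subset[\frac13,\frac23]$ such that
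\begin{itemize}
\item[(i)] $v=u^-$ for $t\le\frac13$ and $v=u^+$ for $t\ge\frac23$;
\item[(ii)] $v$ is smooth on $\T^d\times([0,1]\setminus B)$, and the upper Minkowski dimension of $B$ is at most $\frac{2h}{1-h}$;
\item[(iii)] $v\in L^p(0,1;C^\sigma(\T^d))$ whenever $1\le p<\infty$ and $0<\sigma<h+\frac{1-3h}{p}$.
\end{itemize}
\end{theorem}

For instance, we may join the shear flow $u^-=(\sin x_2,0,\dots,0)$ to $u^+=0$. The resulting solution loses all of its energy $E(t)=\int|v|^2(x,t)\,dx$. Whenever the energy is not conserved, the exponents in (ii) and (iii) are optimal. To state this, we introduce the structure functions
\[
\mathscr S_p(\ell):=\int_0^1\int_{\T^d}\fint_{|y|<\ell}|v(x+y,t)-v(x,t)|^p\,dy\,dx\,dt .
\]

\begin{corollary}\label{c:exact}
If $u^-$ and $u^+$ have different energies, then the Hausdorff and Minkowski dimensions of $B$ are equal to $\frac{2h}{1-h}$, and
\begin{equation}\label{e:beta}
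\zeta_p:=\lim_{\ell\downarrow0}\frac{\log\mathscr S_p(\ell)}{\log\ell}=hp+1-3h\qquad\text{for every }p\in[1,\infty).
\end{equation}
\end{corollary}

\begin{corollary}\label{c:diagram}
Let $1\le p\le\infty$ and $0<\sigma\le1$.
\begin{itemize}
\item[(a)] If $\sigma>\max\{\frac13,\frac1p\}$, every weak solution in $L^\infty_tL^2_x\cap L^p_tC^\sigma_x$ conserves the energy.
\item[(b)] If $\sigma<\max\{\frac13,\frac1p\}$, there is a continuous weak solution in $L^p_tC^\sigma_x$ which does not.
\end{itemize}
\end{corollary}

Part (a) follows from the argument of \cite{CET} and is included for completeness. Part (b) is known for $p\ge3$. The new range $1\le p<3$ is the whole segment which joins Onsager's space $L^3_tC^{1/3}_x$ to the Lipschitz class $L^1_tC^1_x$.

\subsection{Onsager's conjecture and intermittency}
Onsager \cite{Onsager} predicted that $\frac13$ is the H\"older threshold for the conservation of energy. Conservation above the threshold is due to Eyink \cite{Eyink} and to Constantin, E and Titi \cite{CET}. The first continuous solutions which dissipate energy were constructed by De Lellis and Sz\'ekelyhidi \cite{DS}. The program started there led to Isett's proof of the conjecture \cite{Isett}, to dissipative solutions with any exponent below $\frac13$ \cite{BDSV}, and to the planar case \cite{GR}. A recent survey is \cite{Drivas}.

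Conservation of energy only concerns the third structure function: a solution which does not conserve energy must have $\zeta_3\le1$. Kolmogorov's theory predicts $\zeta_p=p/3$, but measured exponents deviate from this line. The simplest model of the deviation is the $\beta$-model of Frisch, Sulem and Nelkin \cite{FSN}. In it, eddies of size $\ell$ have velocity $\ell^h$ and are active on a fraction $\ell^{1-3h}$ of space-time, which gives \eqref{e:beta}. By Corollary \ref{c:exact}, each of these scaling laws is obeyed by an Euler flow, for all $p\geq 1$ at once.

Intermittent Euler flows have been constructed before, in other function spaces. The spatially intermittent solutions of \cite{BMNV,NV,GKN} have almost half a derivative in $L^2$. Those of \cite{NV,GKN} also have almost a third of a derivative in $L^3$, and in \cite{GKN} they satisfy the local energy inequality. They are not known to be bounded. Intermittency in time appears in \cite{Buckmaster,BDS}, where the regularity $L^1_tC^{1/3-}_x$ was reached. Cheskidov and Luo \cite{CL} obtained non-conservative solutions in $L^{3/2-}_tC^{1/3}_x\cap L^1_tC^{1-}_x$, without a bound in $L^\infty_tL^2_x$. For $h=0$, Theorem \ref{t:main} gives a single continuous solution which belongs to $L^p_tC^{1/p-}_x$ for every $p$.

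\subsection{The singular set}
The energy of a $C^h$ solution is H\"older continuous with exponent $\frac{2h}{1-h}$, see \cite{IsettTime,CDR}. De Rosa and Haffter \cite{DH} deduced that, if the energy is not constant, the set of singular times has Hausdorff dimension at least $\frac{2h}{1-h}$. They conjectured that this bound is sharp for every $h<\frac13$. They also constructed examples with dimension at most $\frac12+\frac{h}{1-h}+\eps$, which is always larger than $\frac12$. Corollary \ref{c:exact} proves their conjecture, with no loss in the exponent or in the dimension. Related lower bounds in space-time are given in \cite{DI,DDII}.

\subsection{Comments on the proof}
The solution is the limit of a sequence of Euler--Reynolds flows, as in \cite{DS}. The inductive step, however, is organized differently.

{\bf 1)}\, In the H\"older schemes quoted above, a perturbation creates a new error at all the times at which it is present. The next perturbation must then be present at those times too. Our perturbations are waves which solve the Euler equations \emph{exactly}, except during the short intervals in which they are switched on or off. There are no transport, oscillation or Nash errors.

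{\bf 2)}\, The dimension comes from the following count. A wave of generation $q$ has frequency $\lambda_q$ and amplitude $a_q\approx\lambda_q^{-h}$. Switching it off with a stress of size $a_{q+1}^2$ takes $(a_q/a_{q+1})^2$ of its turnover times $(\lambda_qa_q)^{-1}$. In each turnover time we use a few waves of generation $q+1$. Hence generation $q$ has about $a_q^{-2}\approx\lambda_q^{2h}$ switching intervals, of length about $\lambda_q^{h-1}$. The condition $h<\frac13$ says that a wave can be switched on in less time than it lives.

{\bf 3)}\, The difficulty is that a wave has to live for a very large number of its own turnover times, while fast shear flows are unstable. We therefore work with analytic functions. We write the equations in the Lagrangian coordinates of the \emph{unknown mean flow}, with the phase as an extra variable. In these variables the Cauchy--Kovalevskaya theorem applies uniformly in the frequency (Proposition \ref{p:wave}). Coordinates which follow a mean flow go back to Andrews and McIntyre \cite{AM}. The need to adapt the phase of a strong oscillation to the mean flow it generates was analysed by Cheverry \cite{Cheverry}. Analyticity plays a similar role in the quasineutral limit \cite{Grenier} and for the hydrostatic equations \cite{KTVZ}.

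{\bf 4)}\, We borrow three ideas from earlier iterations. Comparing a flow with exact solutions through an antidivergence is the basis of Isett's gluing \cite{Isett}. Concentrating the stress in time in order to control the singular set comes from \cite{BCV,DH}. Waves with different directions are separated in time, as in \cite{CL,GR}. We use neither Beltrami nor Mikado flows, and the proof is the same in all dimensions.

{\bf 5)}\, Our solutions are intermittent in time only, and their energy is not monotone. By weak-strong uniqueness, a solution with non-increasing energy cannot leave a classical solution, so monotonicity is in general incompatible with (i). We do not address the borderline case of Corollary \ref{c:diagram}. The thresholds for uniqueness are a separate question, for which we refer to \cite{CZZ,Choi,HQSZ,Coiculescu}.

\section{Setup and plan of the paper}

For $r>0$ let $\St_r:=\{x\in\C^d/(2\pi\Z)^d:|\Im x|<r\}$. If a function $f$ on $\T^d$ extends holomorphically to $\St_r$, we set
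\[
|f|_r:=\sup_{\St_r}|f| .
\]
We use the Euclidean norm for vectors and the operator norm for matrices. If $f$ depends on time, bounds on $|f|_r$ are meant to hold uniformly in time. The supremum norm on $\T^d$ is $\|f\|_0$.

Let $\Q:=\nabla\Delta^{-1}\div$ and $\P:=\Id-\Q$, where $\Delta^{-1}$ annihilates constants. For a vector field $f$ let
\[
\RR f:=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T-(\div\Delta^{-1}f)\,\Id .
\]
Then $\RR f$ is symmetric and $\div\RR f=f-\fint f$. Our conventions are $(\nabla f)_{ij}=\partial_jf_i$ and $(\div R)_i=\partial_jR_{ij}$.

\begin{definition}
An \emph{Euler--Reynolds flow of width $r$} on a compact interval $I$ is a pair $(v,R)$ with the following properties. The field $v:\T^d\times I\to\R^d$ is continuous, divergence-free and has zero spatial average. The field $R$ takes values in the real symmetric matrices and is continuous except at finitely many times. The norms $|v|_r$ and $|R|_r$ are bounded on $I$, and, in the sense of distributions,
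\begin{equation}\label{e:ER}
\partial_tv+\P\div(v\otimes v)=\P\div R .
\end{equation}
\end{definition}

Two flows on adjacent intervals can be concatenated if their velocities agree at the common endpoint. The system is invariant under the time reversal $(v,R)(t)\mapsto(-v,R)(-t)$.

The next proposition is the inductive step. It replaces a stress which is spread over an interval by a stress supported in a few much shorter intervals.

\begin{proposition}\label{p:iterate}
For every $\eps\in(0,1)$ there is $\lambda_*(\eps)\ge2^{1/\eps}$, depending also on $d$, with the following property. Let $\lambda\ge\lambda_*(\eps)$, and let $\bar\lambda,L,\delta,\tau,\Theta>0$ satisfy
\begin{equation}\label{e:hyp}
\lambda^{1+\eps}\le\bar\lambda\le\lambda^2,\qquad \lambda\delta^{1/2}\le L,\qquad L\tau\le\lambda^{-\eps},\qquad\Theta\le\lambda^{-\eps}\tau .
\end{equation}
Let $(v,R)$ be an Euler--Reynolds flow of width $1/\lambda$ on an interval $I$ of length $\tau$, with
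\[
|\nabla v|_{1/\lambda}\le L,\qquad|R|_{1/\lambda}\le\delta .
\]
Then there is an Euler--Reynolds flow $(\bar v,\bar R)$ of width $1/\bar\lambda$ on $I$ such that $\bar v=v$ at both endpoints of $I$ and
\begin{align}
\|\bar v-v\|_0&\le\lambda^\eps\delta^{1/2},\label{e:out0}\\
|\nabla\bar v|_{1/\bar\lambda}&\le\lambda^\eps\bigl(L+\bar\lambda\delta^{1/2}\bigr),\label{e:out1}\\
|\bar R|_{1/\bar\lambda}&\le\lambda^\eps\,\frac{\delta^{1/2}}{\bar\lambda\,\Theta}.\label{e:outR}
\end{align}
Moreover, $\bar R$ vanishes outside at most $\lambda^\eps$ closed subintervals of $I$, of length $\Theta$ and with disjoint interiors.
\end{proposition}

We first deduce from it the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{t:main}]
{\bf Step 1: parameters.} Let $\gamma_0:=(1-3h)/100$. Choose $\lambda_0\ge\lambda_*(\gamma_0^2)$ so large that $|u^\pm|_{2/\lambda_0}$ is bounded. Define recursively
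\[
\lambda_{q+1}:=\lambda_q^{1+\gamma_q},\qquad
\gamma_{q+1}:=\begin{cases}\gamma_q/2&\text{if }\lambda_{q+1}\ge\lambda_*(\gamma_q^2/4),\\ \gamma_q&\text{otherwise.}\end{cases}
\]
Then $\lambda_q\ge\lambda_*(\gamma_q^2)$ for every $q$, $\lambda_q\to\infty$ and $\gamma_q\to0$. We will apply the proposition with $\eps=\gamma_q^2$. Set
\[
\Gamma_q:=\lambda_{q+1}/\lambda_q,\qquad\nu_q:=\lambda_q^{\gamma_q^2}=\Gamma_q^{\gamma_q}.
\]
These numbers satisfy
\begin{equation}\label{e:nu}
\nu_q\ge2,\qquad\nu_q^{1/4}\le\nu_{q+1}\le\nu_q^2,\qquad\Gamma_{q+1}\le\nu_q\Gamma_q,\qquad\Gamma_q^{1-3h}\ge\nu_q^{100}.
\end{equation}
For a constant $a_0>0$, fixed below, let $a_{q+1}:=a_q\Gamma_q^{-h}\nu_q^{-12}$ and
\[
L_q:=\nu_q^5\lambda_qa_q,\qquad\delta_q:=a_{q+1}^2,\qquad\tau_q:=\frac1{\nu_qL_q},\qquad\Theta_q:=\frac{\nu_q^4\,a_q}{\lambda_q\,a_{q+1}^2}.
\]
From \eqref{e:nu} we get $\lambda_q\delta_q^{1/2}\le L_q\le\lambda_{q+1}a_{q+1}$ and
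\begin{equation}\label{e:ratios}
\frac{\Theta_q}{\tau_q}=\nu_q^{34}\Gamma_q^{2h}\ge1,\qquad
\frac{\Theta_{q+1}}{\tau_q}=\nu_{q+1}^{28}\nu_q^{18}\Gamma_q^{h-1}\Gamma_{q+1}^{2h}\le\nu_q^{75}\Gamma_q^{3h-1}\le\frac1{2\nu_q}.
\end{equation}

{\bf Step 2: iteration.} We construct Euler--Reynolds flows $(v_q,R_q)$ of width $1/\lambda_q$ on $[0,1]$ and nested compact sets $B_q$. Each $B_q$ is a union of $N_q$ intervals of length $\Theta_q$ with disjoint interiors, and
\begin{equation}\label{e:ind}
R_q=0\ \text{ for }t\notin B_q,\qquad|\nabla v_q|_{1/\lambda_q}\le L_q,\quad|R_q|_{1/\lambda_q}\le\delta_q\ \text{ for }t\in B_q .
\end{equation}
Let $\eta(t)$ be smooth, with $\eta=0$ for $t\le\frac13$ and $\eta=1$ for $t\ge\frac23$. With $g:=u^+-u^-$, put
\[
v_0:=u^-+\eta g,\qquad R_0:=\eta'\RR g-\eta(1-\eta)\,g\otimes g,\qquad B_0:=[\tfrac13,\tfrac23].
\]
This is an Euler--Reynolds flow. Now $L_0$ is proportional to $a_0$, $\delta_0$ to $a_0^2$ and $\Theta_0$ to $1/a_0$. We can therefore fix $a_0$ so that \eqref{e:ind} holds for $q=0$ and $N_0:=1/(3\Theta_0)$ is an integer.

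Given $(v_q,R_q)$, divide each interval of $B_q$ into at most $2\Theta_q/\tau_q$ pieces with length in $[\tau_q/2,\tau_q]$. On each piece apply Proposition \ref{p:iterate} with
\[
(\eps,\lambda,\bar\lambda,L,\delta,\Theta)=(\gamma_q^2,\lambda_q,\lambda_{q+1},L_q,\delta_q,\Theta_{q+1}).
\]
The conditions \eqref{e:hyp} hold by Step 1. Outside $B_q$ we leave the flow unchanged. This defines $(v_{q+1},R_{q+1})$ and $B_{q+1}\subset B_q$. On $B_q$, by \eqref{e:out1}, \eqref{e:outR} and \eqref{e:nu},
\[
|\nabla v_{q+1}|_{1/\lambda_{q+1}}\le2\nu_q\lambda_{q+1}a_{q+1}\le L_{q+1},\qquad
|R_{q+1}|_{1/\lambda_{q+1}}\le\nu_q\nu_{q+1}^{-4}a_{q+2}^2\le\delta_{q+1}.
\]
Thus \eqref{e:ind} propagates. In addition,
\begin{equation}\label{e:count}
N_{q+1}\le2\nu_q\frac{\Theta_q}{\tau_q}N_q\le\Gamma_q^{2h+36\gamma_q}N_q .
\end{equation}
Interpolating between \eqref{e:out0} and the gradient bounds gives, for $0\le\sigma<1$,
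\begin{equation}\label{e:incr}
\|(v_{q+1}-v_q)(t)\|_{C^\sigma}\le C\nu_q^{10}\lambda_{q+1}^\sigma a_{q+1}\,\mathbf 1_{B_q}(t).
\end{equation}

{\bf Step 3: the limit.} For $\sigma=h$ the right hand side of \eqref{e:incr} is at most $C\lambda_q^ha_q\le C2^{-q}\lambda_0^ha_0$. Hence $v_q$ converges in $C([0,1];C^h)$ to a field $v$. Since $R_q\to0$ uniformly, $v$ is a weak solution, and it satisfies (i).

If $h>0$, then $v$ is also H\"older continuous in time. Indeed, its spatial mollification $v_\ell$ satisfies $\|v-v_\ell\|_0\le C\ell^h$. The equation and the Schauder estimates give $\|\partial_tv_\ell\|_0\le C\ell^{h-1}$, and it suffices to compare $v(t)$ and $v(s)$ with $\ell=|t-s|$.

Let $B:=\bigcap_qB_q$. Near any time outside $B$ we have $v=v_q$ and $R_q=0$ for some $q$. There $v$ is analytic in $x$, and so it is smooth in $(x,t)$ by the equation. Since $\gamma_q\to0$, the definitions and \eqref{e:count} give
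\[
\lambda_{q+1}=\lambda_q^{1+o(1)},\quad\nu_q=\lambda_q^{o(1)},\quad a_q=\lambda_q^{-h+o(1)},\quad\Theta_q=\lambda_q^{h-1+o(1)},\quad N_q\le\lambda_q^{2h+o(1)}.
\]
If $\Theta_{q+1}\le\ell<\Theta_q$, then $B$ is covered by $N_{q+1}\le\ell^{-\frac{2h}{1-h}+o(1)}$ intervals of length $\ell$. This proves (ii). Finally $|B_q|\le\lambda_q^{3h-1+o(1)}$, so \eqref{e:incr} yields
\[
\|v_{q+1}-v_q\|_{L^p_tC^\sigma_x}\le\lambda_q^{\sigma-h-\frac{1-3h}p+o(1)}.
\]
As $\lambda_{q+1}\ge2\lambda_q$, these norms are summable in the range of (iii).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:exact} and \ref{c:diagram}]
Let $v_\ell$ be the spatial mollification of a weak solution, with kernel supported in $\{|y|<\ell\}$. Write $\delta_yv=v(\cdot+y)-v$ and $r_\ell=(v\otimes v)_\ell-v_\ell\otimes v_\ell$. As in \cite{CET}, we have $|r_\ell|\le C\fint_{|y|<\ell}|\delta_yv|^2dy$ and $|\nabla v_\ell|\le C\ell^{-1}\fint_{|y|<\ell}|\delta_yv|\,dy$. Therefore
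\begin{equation}\label{e:CET}
\Bigl|\frac d{dt}\int|v_\ell|^2dx\Bigr|=2\Bigl|\int\nabla v_\ell:r_\ell\,dx\Bigr|\le\frac C\ell\int\fint_{|y|<\ell}|\delta_yv|^3dy\,dx .
\end{equation}
For $1\le p\le3$ the right hand side is at most $C\ell^{\sigma p-1}\|v\|_{C^\sigma}^p\|v\|_{L^2}^{3-p}$. This proves Corollary \ref{c:diagram}(a) for $p\le3$, and the case $p>3$ follows by inclusion. For (b), apply Theorem \ref{t:main} to two solutions with different energies, with $h=0$ if $p<3$ and with $h=\sigma$ if $p\ge3$.

Now let $v$ be as in Corollary \ref{c:exact}. Integrating \eqref{e:CET} in time gives $\mathscr S_3(\ell)\ge c\ell$ for small $\ell$. By (iii), $\mathscr S_p(\ell)\le\ell^{hp+1-3h+o(1)}$ for all $p\ge1$. In particular \eqref{e:beta} holds for $p=3$. Given $p\ne3$, choose $p'\ge1$ and $\theta\in(0,1)$ with $3=\theta p+(1-\theta)p'$. H\"older's inequality gives $\mathscr S_3\le\mathscr S_p^\theta\mathscr S_{p'}^{1-\theta}$. The bounds on $\mathscr S_3$ and $\mathscr S_{p'}$ then give $\mathscr S_p(\ell)\ge\ell^{hp+1-3h+o(1)}$, which proves \eqref{e:beta}.

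The lower bound on the dimension is trivial for $h=0$. For $h>0$ we recall the argument of \cite{DH}. We have $|E-\int|v_\ell|^2|=|\int\tr r_\ell|\le C\ell^{2h}$, so \eqref{e:CET} gives
\[
|E(t)-E(s)|\le C\ell^{2h}+C|t-s|\ell^{3h-1}.
\]
Choosing $\ell=|t-s|^{1/(1-h)}$ shows that $E\in C^{2h/(1-h)}$. The function $E$ is not constant, but it is locally constant outside $B$. Hence $E(B)$ has positive length, and $B$ has positive Hausdorff measure of dimension $\frac{2h}{1-h}$.
\end{proof}

\subsection{Construction of $\bar v$}
It remains to prove Proposition \ref{p:iterate}. Let $u$ be the exact solution which agrees with $v$ at the final time of $I$. At the initial time we will have $v-u=\P\div S$, where $S$ is a symmetric tensor of size $\tau\delta$. We then run a bounded number of exact waves, one after the other. The mean stress of each wave removes one component of $S$, up to a small relative error. After several rounds $S$ is so small that we can interpolate linearly to $u$.

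Section \ref{s:prelim} collects some facts about analytic functions. The waves are constructed in Section \ref{s:waves}, and their effect on $S$ is computed in Section \ref{s:mean}. The pieces are put together in Section \ref{s:conclusion}.

\section{Analytic preliminaries}\label{s:prelim}

\subsection{Multipliers}
A \emph{multiplier of order zero} is a Fourier multiplier on $\T^d$ whose symbol is smooth and homogeneous of degree zero away from the origin. Examples are $\P$, $\Q$ and $\RR\div$. By the Schauder estimates, such an operator $T$ is bounded on $C^\alpha(\T^d)$ for every $\alpha\in(0,1)$. For $0<r'<r\le1$ we have
\begin{equation}\label{e:cauchy}
|\nabla f|_{r'}\le\frac C{r-r'}|f|_r,\qquad|Tf|_{r'}\le\frac{C_\alpha}{(r-r')^\alpha}|f|_r,\qquad|\RR f|_r\le C|f|_r .
\end{equation}
The first inequality is Cauchy's estimate. By interpolation it bounds the $C^\alpha$ norm of $f(\cdot+iy)$, $|y|<r'$, by $C(r-r')^{-\alpha}|f|_r$, and the second inequality follows. The third holds because the kernel of $\RR$ is integrable.

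\subsection{Flows}
Let $U$ be a time-dependent real vector field with $|\nabla U|_r\le L$, and let $\Phi_t$ be its flow, with $\Phi_0=\mathrm{id}$. Since $U$ is real on $\T^d$, we have $|\Im U(x)|\le L|\Im x|$ on $\St_r$. Gronwall's inequality, applied to complex trajectories, shows that
\begin{equation}\label{e:flow}
\Phi_s\circ\Phi_t^{-1}\ \text{ maps }\ \St_{\rho e^{-L|t-s|}}\ \text{ holomorphically into }\ \St_\rho\qquad(0<\rho\le r).
\end{equation}
Only the gradient of $U$ enters here. This matters, because our velocities will be much larger than $rL$.

\subsection{The Cauchy--Kovalevskaya theorem}
We use the abstract version of Nirenberg and Nishida \cite{Nishida} in the following form.

\begin{theorem}\label{t:CK}
Let $X_\rho$, $0<\rho\le1$, be Banach spaces with $X_\rho\subset X_{\rho'}$ and $\|\cdot\|_{\rho'}\le\|\cdot\|_\rho$ for $\rho'<\rho$. Assume that, for all $\rho'<\rho$, the map $\mathcal F$ is continuous from $\R\times\{\|Y\|_\rho<1\}$ to $X_{\rho'}$ and satisfies there
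\[
\|\mathcal F(t,Y)\|_{\rho'}\le\frac K{\rho-\rho'},\qquad\|\mathcal F(t,Y)-\mathcal F(t,Y')\|_{\rho'}\le\frac{K\|Y-Y'\|_\rho}{\rho-\rho'}.
\]
Then the problem $\dot Y=\mathcal F(t,Y)$, $Y(0)=0$ has a solution $Y\in C^1([0,c_*/K];X_{3/4})$ with $\|Y\|_{3/4}<1$, where $c_*>0$ is a universal constant.
\end{theorem}

\section{Exact oscillatory solutions}\label{s:waves}

The following proposition is the core of the paper. The field $w$ is a wave with frequency $\Lambda k$, polarization $\xi$ and amplitude $A$, riding on a mean flow $U$. Apart from the harmless factor $\Lambda^\alpha$, its lifespan does not depend on $\Lambda$.

\begin{proposition}\label{p:wave}
Fix $\alpha\in(0,1)$, $k\in\Z^d\setminus\{0\}$ and $\xi\in\R^d$ with $k\cdot\xi=0$. There are constants $c,C>0$ with the following property. Let $r\in(0,1]$, $\Lambda\in\N$ and $L,a,\tau>0$ satisfy
\begin{equation}\label{e:wavehyp}
\Lambda r\ge1,\qquad a\le rL,\qquad\Lambda^\alpha L\tau\le c .
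\end{equation}
Let $U_0$ be a real divergence-free field with zero average and let $A$ be a real function, with $|\nabla U_0|_r\le L$ and $|A|_r\le a$. Let $\chi:[0,\tau]\to[0,1]$ be continuous and piecewise linear. Then there are fields $U,w,\Sigma$ on $\T^d\times[0,\tau]$, with $U(0)=U_0$, such that:
\begin{itemize}
\item[(a)] The pairs $(U,-\chi^2\Sigma)$ and $(U+\chi w,\ \chi'\RR w)$ are Euler--Reynolds flows, of width $cr$ and $c/\Lambda$ respectively.
\item[(b)] We have $|\nabla U|_{cr}\le C\Lambda^\alpha L$ and $|\Sigma|_{cr}\le Ca^2$. If $\Phi_t$ is the flow of $U$, then
\[
|\Sigma(t)\circ\Phi_t-A^2\xi\otimes\xi|_{cr}\le Ca^2\bigl(\Lambda^\alpha L\tau+(\Lambda r)^{-2}\bigr).
\]
\item[(c)] We have $|w|_{c/\Lambda}\le C\Lambda^\alpha a$ and, for every $n\in\N$,
\[
|\RR w|_{c/\Lambda}\le C_n\Lambda^\alpha a\bigl(\Lambda^{-1}+(\Lambda r)^{-n}\bigr).
\]
\end{itemize}
\end{proposition}

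In particular, $U+\chi w$ is an exact solution of the Euler equations wherever $\chi$ is constant.

\begin{proof}
We look for a map $\Phi(t,y)$, a field $m(t,y)$ and a profile $W(t,y,\theta)$, $\theta\in\T^1$, such that
\[
\partial_t\Phi=m,\qquad U\circ\Phi=m,\qquad w(t,\Phi(t,y))=W(t,y,\Lambda k\cdot y).
\]
We write $\av f$ for the average of $f(y,\theta)$ in $\theta$, and $\partial_\theta^{-1}f$ for the primitive of $f-\av f$ with zero average. We also set $\nabla^\Lambda:=\nabla_y+\Lambda k\,\partial_\theta$.

\medskip
{\bf Step 1: function spaces.} For $0<\rho\le1$ let
\[
D_\rho:=\{(y,\theta):|\Im y|<\rho r/2,\ |\Im\theta|<\rho\}.
\]
For $f$ periodic and holomorphic on $D_\rho$ and $(\zeta,\vartheta)\in D_\rho$, put
\[
f^{\zeta,\vartheta}(y):=f(y+\zeta,\vartheta+\Lambda k\cdot y)\quad(y\in\T^d),\qquad
\|f\|_\rho:=\sup_{(\zeta,\vartheta)\in D_\rho}\|f^{\zeta,\vartheta}\|_{C^{\alpha/3}(\T^d)}.
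\]
This norm dominates $\sup_{D_\rho}|f|$ and defines a Banach algebra. The following facts hold with constants independent of $\Lambda$ and $r$.

First, $\av\cdot$ and $\partial_\theta^{-1}$ are bounded, since they are convolutions in $\theta$ with integrable kernels. Second, the map $(\zeta,\vartheta)\mapsto f^{\zeta,\vartheta}$ is holomorphic with values in $C^{\alpha/3}$, so that
\begin{equation}\label{e:slow}
r\|\nabla_yf\|_{\rho'}+\|\partial_\theta f\|_{\rho'}\le\frac C{\rho-\rho'}\|f\|_\rho .
\end{equation}
Third, let $\Q^\Lambda$ act on the Fourier mode $e^{i(\eta\cdot y+n\theta)}$ by the symbol of $\Q$ at the frequency $\eta+n\Lambda k$. Then $(\Q^\Lambda f)^{\zeta,\vartheta}=\Q(f^{\zeta,\vartheta})$. Hence $\Q^\Lambda$ is bounded for $\|\cdot\|_\rho$, by the Schauder estimates.

For the profile we use the stronger norm
\[
\|W\|^*_\rho:=\|W\|_\rho+r\|\nabla_yW\|_\rho+\|\partial_\theta W\|_\rho .
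\]

\medskip
{\bf Step 2: the projection in moving coordinates.} Let $F=F(y)$ be a matrix field with $\|F-\Id\|_\rho<2c_0$, where $c_0\le\frac14$ is a small constant. Put $\mathsf g:=(\det F)F^{-1}F^{-T}$ and
\[
\Q_Ff:=F^{-T}\bigl(\Id+\Q^\Lambda(\mathsf g-\Id)\bigr)^{-1}\Q^\Lambda\bigl((\det F)F^{-1}f\bigr),\qquad\P_F:=\Id-\Q_F .
\]
If $c_0$ is small enough, the inverse is given by a Neumann series. So $\Q_F$ is bounded for $\|\cdot\|_\rho$ and depends holomorphically on $F$. It commutes with translations in $\theta$, and hence with $\av\cdot$.

Suppose that $F=\nabla\Phi$, where $\Phi-\mathrm{id}$ is real and periodic, so that $\Phi$ is a diffeomorphism of $\T^d$. For $\vartheta\in\R$ define the Eulerian form of $f$ by
\[
f^{[\vartheta]}:=f^{0,\vartheta}\circ\Phi^{-1}.
\]
We claim that
\begin{equation}\label{e:conj}
(\Q_Ff)^{[\vartheta]}=\Q\bigl(f^{[\vartheta]}\bigr).
\end{equation}
Indeed, $X:=F^T\Q_Ff$ satisfies $X=\Q^\Lambda X$ and $\Q^\Lambda\bigl(\mathsf gX-(\det F)F^{-1}f\bigr)=0$. Thus $X^{0,\vartheta}=\nabla\phi$ for a periodic function $\phi$, and
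\[
\div\bigl((\det F)F^{-1}(F^{-T}\nabla\phi-f^{0,\vartheta})\bigr)=0 .
\]
By the Piola identity this says that $\nabla(\phi\circ\Phi^{-1})-f^{[\vartheta]}$ is divergence-free, which is \eqref{e:conj}.

\medskip
{\bf Step 3: the system.} The unknowns are $F(t,y)$ and $M(t,y)$, which stand for $\nabla\Phi$ and $\nabla m$, and $W(t,y,\theta)$. Put
\[
H:=MF^{-1},\qquad\NN:=(\nabla_yW)F^{-1}W-\bigl(\partial_\theta^{-1}\tr(\nabla_yW\,F^{-1})\bigr)\,\partial_\theta W .
\]
We solve
\begin{equation}\label{e:system}
\left\{\begin{aligned}
\partial_tF&=M,\\
\partial_tM&=\Q_F\bigl(\tr(H^2)\Id\bigr)F-\chi^2\,\nabla_y\P_F\av\NN,\\
\partial_tW&=(2\Q_F-\Id)(HW)-\chi\,\P_F\bigl(\NN-\av\NN\bigr),
\end{aligned}\right.
\end{equation}
where $\Q_F$ acts on a matrix column by column. The initial data are $F=\Id$, $M=\nabla U_0$ and
\[
W_0:=\frac{(k\cdot\nabla^\Lambda\psi)\,\xi-(\xi\cdot\nabla^\Lambda\psi)\,k}{\Lambda|k|^2},\qquad\psi:=\sqrt2A(y)\sin\theta .
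\]
The field $W_0(y,\vartheta+\Lambda k\cdot y)$ is divergence-free and has zero average for every $\vartheta$. Since $k\cdot\xi=0$,
\begin{equation}\label{e:W0}
W_0=\sqrt2A\cos\theta\;\xi+\frac{\sqrt2\sin\theta}{\Lambda|k|^2}\bigl((k\cdot\nabla A)\xi-(\xi\cdot\nabla A)k\bigr).
\end{equation}
Because $\Lambda r\ge1$, interpolation gives $\|\nabla U_0\|_1\le\bar L$ and $\|W_0\|_1^*\le\bar a$, where
\[
\bar L:=C_0\Lambda^{\alpha/3}L,\qquad\bar a:=C_0\Lambda^{\alpha/3}a\le r\bar L .
\]

Write \eqref{e:system} as $\dot Y=\mathcal F(t,Y)$ for $Y=(F-\Id,\,M-\nabla U_0,\,W-W_0)$, extending $\chi$ by constants outside $[0,\tau]$. We use the norm
\[
\|Y\|_\rho:=c_0^{-1}\|F-\Id\|_\rho+\bar L^{-1}\|M-\nabla U_0\|_\rho+\bar a^{-1}\|W-W_0\|_\rho^* .
\]
On the complex ball $\|Y\|_\rho<2$ we have
\[
\|M\|_\rho+\|H\|_\rho\le C\bar L,\qquad\|\NN\|_\rho\le C\bar a^2/r\le C\bar L\bar a .
\]
So the right hand side of the third equation is bounded by $C\bar L\bar a$ in $\|\cdot\|_\rho$. By \eqref{e:slow} it is bounded by $C\bar L\bar a/(\rho-\rho')$ in $\|\cdot\|^*_{\rho'}$. The right hand side of the second equation is bounded in $\|\cdot\|_{\rho'}$ by
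\[
C\bar L^2+\frac{C\bar a^2}{r^2(\rho-\rho')}\le\frac{C\bar L^2}{\rho-\rho'} .
\]
Therefore $\|\mathcal F(t,Y)\|_{\rho'}\le C\bar L/(\rho-\rho')$. Since $\mathcal F$ is holomorphic in $Y$, the corresponding Lipschitz bound on the ball $\|Y\|_\rho<1$ follows from Cauchy's estimate.

Let $X_\rho$ be the closed real subspace in which all components are real on the real domain, $F-\Id$ and $M$ are gradients of periodic fields, and $\av W=0$. We check that $\mathcal F$ preserves these conditions. Only the second equation needs an argument. The columns of the Hessian $\nabla^2\Delta^{-1}f$ are the fields $\Q(fe_i)$. Hence, by \eqref{e:conj} and the chain rule, the right hand side of the second equation equals $\nabla_y\mathsf b$, where
\begin{equation}\label{e:b}
\mathsf b:=\Bigl(\nabla\Delta^{-1}\bigl(\tr(H^2)\circ\Phi^{-1}\bigr)\Bigr)\circ\Phi-\chi^2\P_F\av\NN .
\end{equation}
Here $F$ determines $\Phi$ up to an additive constant, which does not affect $\mathsf b$.

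Theorem \ref{t:CK} and \eqref{e:wavehyp} now give a solution on $[0,\tau]$ with $\|Y\|_{3/4}<1$. Integrating the equation,
\begin{equation}\label{e:Ysmall}
\|Y(t)\|_{1/2}\le C\bar L\tau .
\end{equation}

\medskip
{\bf Step 4: the Eulerian equations.} Define $m:=U_0+\int_0^t\mathsf b$ and $\Phi:=\mathrm{id}+\int_0^tm$. Then $\nabla m=M$ and $\nabla\Phi=F$. Put
\[
U:=m\circ\Phi^{-1},\qquad w^\vartheta:=W^{[\vartheta]},\qquad w:=w^0,\qquad\Sigma:=\av{W\otimes W}\circ\Phi^{-1}.
\]
Thus $\Phi$ is the flow of $U$, and $\nabla U\circ\Phi=H$. Let $D_t:=\partial_t+U\cdot\nabla$ and $\bar\NN:=\av\NN\circ\Phi^{-1}$. By \eqref{e:conj}, \eqref{e:system} and \eqref{e:b},
\begin{align}
D_tU&=\nabla\Delta^{-1}\tr\bigl((\nabla U)^2\bigr)-\chi^2\P\bar\NN,\label{e:U}\\
D_tw^\vartheta&=(2\Q-\Id)(w^\vartheta\cdot\nabla U)-\chi\P\bigl(\NN^{[\vartheta]}-\bar\NN\bigr).\label{e:w}
\end{align}
The divergence of \eqref{e:U} is
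\[
D_t\div U=-\fint\tr\bigl((\nabla U)^2\bigr)=-\fint(\div U)^2 .
\]
Hence $\div U=0$, and the first term on the right of \eqref{e:U} equals $\Q(U\cdot\nabla U)$. Next, $\div D_tw^\vartheta=D_t\div w^\vartheta+\div(w^\vartheta\cdot\nabla U)$. So \eqref{e:w} gives $D_t\div w^\vartheta=0$, and $\div w^\vartheta=0$ for every $\vartheta$. In terms of the profile this reads
\[
\tr(\nabla_yW\,F^{-1})+\Lambda\,\partial_\theta(k\cdot F^{-1}W)=0 .
\]
Since $\av W=0$ and $F$ does not depend on $\theta$, it follows that
\[
\Lambda\,k\cdot F^{-1}W=-\partial_\theta^{-1}\tr(\nabla_yW\,F^{-1}).
\]
This identity is the reason why the large parameter $\Lambda$ does not appear in $\NN$. It shows that $\NN=(F^{-1}W)\cdot\nabla^\Lambda W$, that is,
\[
\NN^{[\vartheta]}=w^\vartheta\cdot\nabla w^\vartheta=\div(w^\vartheta\otimes w^\vartheta).
\]
Averaging in $\vartheta$ gives $\bar\NN=\div\Sigma$. We apply $\P$ to \eqref{e:w} and obtain
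\begin{align*}
\partial_tU+\P\div(U\otimes U+\chi^2\Sigma)&=0,\\
\partial_tw+\P\div\bigl(U\otimes w+w\otimes U+\chi(w\otimes w-\Sigma)\bigr)&=0 .
\end{align*}
In particular the averages of $U$ and $w$ remain zero. Adding $\chi$ times the second equation to the first, the terms with $\Sigma$ cancel:
\[
\partial_t(U+\chi w)+\P\div\bigl((U+\chi w)\otimes(U+\chi w)\bigr)=\chi'w=\P\div(\chi'\RR w).
\]
These are the equations claimed in (a).

\medskip
{\bf Step 5: estimates.} The map $\Phi$ is real on $\T^d$ and holomorphic on $\St_{r/4}$, with $|\nabla\Phi-\Id|\le\frac14$. For $x\in\St_{r/8}$, the map $y\mapsto x+y-\Phi(y)$ is a contraction of the strip $\{|\Im y|\le2|\Im x|\}$. Hence $\Phi^{-1}$ is holomorphic on $\St_{r/8}$, and
\begin{equation}\label{e:inverse}
|\Im\Phi^{-1}(x)|\le2|\Im x| .
\end{equation}
This gives $|\nabla U|_{cr}\le C\bar L$. By \eqref{e:W0} and \eqref{e:Ysmall}, on $\St_{r/4}$ we have
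\[
|\av{W_0\otimes W_0}-A^2\xi\otimes\xi|\le\frac{Ca^2}{(\Lambda r)^2},\qquad
|\av{W\otimes W}-\av{W_0\otimes W_0}|\le C\bar a^2\bar L\tau\le Ca^2\Lambda^\alpha L\tau .
\]
Together with \eqref{e:wavehyp} and \eqref{e:inverse}, this proves (b).

If $c$ is small, then by \eqref{e:inverse} the point $(\Phi^{-1}(x),\Lambda k\cdot\Phi^{-1}(x))$ lies in $D_{1/4}$ for every $x\in\St_{2c/\Lambda}$. Therefore
\begin{equation}\label{e:restrict}
|f^{[0]}|_{2c/\Lambda}\le\sup_{D_{1/4}}|f| ,
\end{equation}
which gives the bound on $w$.

To estimate $\RR w$ we use a nonstationary phase expansion, as in \cite{DS}. Let $\mathcal T:=-(\Lambda|k|^2)^{-1}k\cdot\nabla_y\partial_\theta^{-1}$. If $\av f=0$, then $f=(\Lambda|k|^2)^{-1}k\cdot\nabla^\Lambda\partial_\theta^{-1}f+\mathcal Tf$. Iterating,
\[
W=k\cdot\nabla^\Lambda Z+\mathcal T^nW,\qquad Z:=\frac1{\Lambda|k|^2}\sum_{j=0}^{n-1}\partial_\theta^{-1}\mathcal T^jW .
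\]
By Cauchy's estimate, $|Z|\le C_n\bar a/\Lambda$ and $|\mathcal T^nW|\le C_n\bar a(\Lambda r)^{-n}$ on $D_{1/4}$. The field $b:=(Fk)\circ\Phi^{-1}$ is divergence-free, because $\Phi$ preserves volume. Hence
\[
w=b\cdot\nabla Z^{[0]}+(\mathcal T^nW)^{[0]}=\div\bigl(Z^{[0]}\otimes b\bigr)+(\mathcal T^nW)^{[0]} .
\]
The second bound in (c) now follows from \eqref{e:restrict} and from \eqref{e:cauchy}, used with exponent $\alpha/3$.
\end{proof}

\section{Estimates on the mean flow}\label{s:mean}

We now show that, for short times, the difference of two Euler--Reynolds flows is described by the time integral of the difference of their stresses. This is an analytic counterpart of the estimates on vector potentials in \cite{Isett,BDSV}.

\begin{lemma}\label{l:compare}
For every $\alpha\in(0,1)$ there are $c,C>0$ with the following property. Let $(U,R_U)$ and $(V,R_V)$ be Euler--Reynolds flows of width $r\le1$ on $[0,\tau]$, and let $G:=R_U-R_V$. Assume that
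\[
|\nabla U|_r\le L,\qquad|\nabla V|_r\le L,\qquad|G|_r\le g,\qquad r^{-\alpha}L\tau\le c,
\]
and that $U(0)-V(0)=\P\div S_0$, with $S_0$ real symmetric and $|S_0|_r\le s$. Then $U-V=\P\div S$ on $[0,\tau]$, where $S$ is real symmetric, $|S|_{r/4}\le C(s+\tau g)$, and
\begin{equation}\label{e:compare}
\Bigl|S(t)\circ\Phi_t-S_0-\int_0^tG(t')\circ\Phi_{t'}\,dt'\Bigr|_{r/16}\le Cr^{-\alpha}L\tau\,(s+\tau g).
\end{equation}
Here $\Phi_t$ is the flow of $U$.
\end{lemma}

\begin{proof}
The difference $f=U-V$ solves the linear equation
\begin{equation}\label{e:lin}
\partial_tf+\P(U\cdot\nabla f+f\cdot\nabla V)=\P\div G .
\end{equation}
By the energy estimate, a divergence-free solution which is smooth in $x$ is determined by its initial value. So it suffices to find a solution of the form $f=\P\div S$ with $S(0)=S_0$.

For such an $f$ define
\[
\tilde S:=S-(\Delta^{-1}\div\div S)\,\Id,\qquad z_{lj}:=\Delta^{-1}(\partial_jf_l-\partial_lf_j).
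\]
Both are multipliers of order zero applied to $S$, and $f=\div\tilde S=\div z$. Since $\div U=0$ and $z$ is antisymmetric,
\[
(U\cdot\nabla f)_i=\partial_j\bigl(U\cdot\nabla\tilde S_{ij}-\tilde S_{il}\,\partial_lU_j\bigr),\qquad(f\cdot\nabla V)_i=\partial_j\bigl(z_{lj}\,\partial_lV_i\bigr).
\]
Let $\mathcal B[S]$ be the symmetric field obtained by applying $\RR\div$ to the matrix with entries $z_{lj}\partial_lV_i-\tilde S_{il}\partial_lU_j$. The difference $\tilde S-S$ is a multiple of the identity, so it contributes only gradients. Hence \eqref{e:lin} holds provided
\begin{equation}\label{e:S}
(\partial_t+U\cdot\nabla)S=G-\mathcal B[S],\qquad S(0)=S_0 .
\end{equation}
Using \eqref{e:cauchy} twice, with exponent $\alpha/2$, we get
\begin{equation}\label{e:B}
|\mathcal B[S]|_{\rho'}\le CL(\rho-\rho')^{-\alpha}|S|_\rho\qquad(0<\rho'<\rho\le r).
\end{equation}

We solve \eqref{e:S} by the series $S=\sum_{n\ge0}S^{(n)}$, where
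\[
S^{(0)}(t)\circ\Phi_t=S_0+\int_0^tG(t')\circ\Phi_{t'}\,dt',\qquad
S^{(n+1)}(t)\circ\Phi_t=-\int_0^t\mathcal B[S^{(n)}](t')\circ\Phi_{t'}\,dt' .
\]
Put $\sigma_n(\rho,t):=|S^{(n)}(t)|_{\rho e^{-Lt}}$. By \eqref{e:flow} and \eqref{e:B},
\[
\sigma_0(r,t)\le s+\tau g,\qquad\sigma_{n+1}(\rho',t)\le CL(\rho-\rho')^{-\alpha}\int_0^t\sigma_n(\rho,t')\,dt' .
\]
We pass from $r$ to $r/2$ in $n$ equal steps and use $n^n\le e^nn!$. This gives
\[
\sigma_n(r/2,t)\le\frac{(CL\tau)^n}{n!}\Bigl(\frac{2n}r\Bigr)^{\alpha n}(s+\tau g)\le(C'r^{-\alpha}L\tau)^n(s+\tau g).
\]
For $c$ small the series converges and $e^{-L\tau}\ge\frac12$, so $|S|_{r/4}\le C(s+\tau g)$. Finally, \eqref{e:compare} follows by integrating \eqref{e:S} along the flow and using \eqref{e:B} and \eqref{e:flow}.
\end{proof}

\section{Conclusion: Proof of Proposition \ref{p:iterate}}\label{s:conclusion}

We may assume $I=[0,\tau]$. Let $\xi_1,\dots,\xi_J$, with $J=d(d+1)/2$, be the vectors $e_i$ and $e_i+e_l$, $i<l$. The matrices $\xi_j\otimes\xi_j$ form a basis of the symmetric matrices, and we write
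\[
S=\sum_{j=1}^JS^j\,\xi_j\otimes\xi_j .
\]
Since $d\ge2$, we can fix $k_j\in\Z^d\setminus\{0\}$ orthogonal to $\xi_j$. Set
\[
\alpha:=\frac\eps{100},\qquad\mu:=\lambda^{2\alpha},\qquad\Lambda:=\lfloor\bar\lambda/\mu\rfloor,\qquad K:=\lceil15/\eps\rceil .
\]
In this section $X\lesssim Y$ means $X\le CY$ with $C=C(d,\eps)$, and $\lambda$ is always taken large in terms of $d$ and $\eps$. Note that $\Lambda^\alpha\le\mu$, that $\lambda/\Lambda\lesssim\mu\lambda^{-\eps}$, and that $C\mu^{10}\le\lambda^{\eps/4}$ for any fixed $C$.

All the widths $r$ which appear below, other than those of the waves, are comparable to $1/\lambda$. So $r^{-\alpha}\lesssim\mu$ and $\Lambda r\ge\lambda^{\eps/2}$. By \eqref{e:hyp},
\begin{equation}\label{e:taudelta}
\lambda\tau\delta\le\lambda^{-\eps}\delta^{1/2}.
\end{equation}
Therefore \eqref{e:cauchy} shows that, for such $r$,
\begin{equation}\label{e:harmless}
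|S|_r\lesssim\tau\delta\quad\Longrightarrow\quad|\P\div S|_{r/2}\le\delta^{1/2},\qquad|\nabla\P\div S|_{r/2}\le\lambda\delta^{1/2}\le L .
\end{equation}

\subsection{The reference solution}
Apply Proposition \ref{p:wave} backward in time from $v(\tau)$, with $r=1/\lambda$, $a=rL$, $A=0$ and $\chi=0$. We obtain an exact solution $u$ on $I$ with $u(\tau)=v(\tau)$. Then apply Lemma \ref{l:compare} backward in time to $(v,R)$ and $(u,0)$, with zero data. The smallness conditions hold because $\mu^2L\tau\le\mu^2\lambda^{-\eps}$. For some $r_0$ comparable to $1/\lambda$ we find
\begin{equation}\label{e:u}
|\nabla u|_{r_0}\lesssim\mu L,\qquad v-u=\P\div\hat S,\qquad|\hat S|_{r_0}\lesssim\tau\delta .
\end{equation}
In particular $\|v-u\|_0\le\delta^{1/2}$, by \eqref{e:harmless}. Put $S_0:=\hat S(0)$, and fix $s_0>0$ with $s_0\lesssim\tau\delta$ and $|S_0^j|_{r_0}\le s_0/2$ for all $j$.

Let $\tau':=\tau/(JK+1)$ and $t_i:=i\tau'$. Note that $\Theta\le\tau'/4$. We construct $\bar v$ successively on the intervals $[t_i,t_{i+1}]$, starting from $\bar v(0)=v(0)$, in such a way that
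\begin{equation}\label{e:Si}
\bar v(t_i)=u(t_i)+\P\div S_i\qquad(0\le i\le JK).
\end{equation}
The real symmetric field $S_i$ will be estimated in the width $r_i:=c_1^ir_0$, where $c_1=c_1(d,\eps)$ is a small constant.

\subsection{One wave}
Fix $i<JK$ and $j\in\{1,\dots,J\}$. Assume that \eqref{e:Si} holds at $t_i$, and that $|S_i^l|_{r_i}\le s$ for all $l$, where $0<s\le s_0$. We construct $(\bar v,\bar R)$ on $[t_i,t_{i+1}]$ and $S_{i+1}$ so that
\begin{equation}\label{e:kill}
|S_{i+1}^j|_{r_{i+1}}\le\lambda^{-\eps/2}s,\qquad|S_{i+1}^l|_{r_{i+1}}\le|S_i^l|_{r_i}+\lambda^{-\eps/2}s\quad(l\ne j).
\end{equation}

Let $\chi$ vanish at $t_i$ and $t_{i+1}$, equal $1$ on $[t_i+\Theta,t_{i+1}-\Theta]$, and be linear on the two remaining intervals. Then $\int\chi^2dt\ge\tau'/2$. Define
\[
A:=\Bigl(\frac{2s+S_i^j}{\int\chi^2dt}\Bigr)^{1/2},\qquad a:=\Bigl(\frac{3s}{\int\chi^2dt}\Bigr)^{1/2}\lesssim\delta^{1/2}.
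\]
The function $2s+S_i^j$ has positive real part on $\St_{r_i}$. So $A$ is holomorphic there, it is real on $\T^d$, and $|A|_{r_i}\le a$. By \eqref{e:harmless}, \eqref{e:u} and \eqref{e:Si} we have $|\nabla\bar v(t_i)|_{r_i/2}\le\mu^2L$. Moreover $a\le\frac12r_i\mu^2L$, by \eqref{e:hyp}.

We can thus apply Proposition \ref{p:wave} on $[t_i,t_{i+1}]$, with initial value $\bar v(t_i)$, vectors $k_j$ and $\xi_j$, width $r_i/2$ and gradient bound $\mu^2L$. We set
\[
\bar v:=U+\chi w,\qquad\bar R:=\chi'\RR w .
\]
Then $\bar v=U$ at $t_i$ and at $t_{i+1}$, and $\bar R$ is supported in two intervals of length $\Theta$. Let $\Phi_t$ be the flow of $U$ starting at time $t_i$. With $r:=cr_i/2$, part (b) of the proposition gives
\[
|\nabla U|_r\lesssim\mu^3L,\qquad|\Sigma|_r\lesssim a^2,\qquad|\Sigma\circ\Phi_t-A^2\xi_j\otimes\xi_j|_r\lesssim\mu^3\lambda^{-\eps}a^2 .
\]

Next we apply Lemma \ref{l:compare} to $(U,-\chi^2\Sigma)$ and $(u,0)$. Since $\tau'a^2\le6s$, we get $U-u=\P\div S$ with $|S|_{r/4}\lesssim s$, and
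\[
S(t_{i+1})\circ\Phi_{t_{i+1}}=S_i-(2s+S_i^j)\,\xi_j\otimes\xi_j+\mathcal E,\qquad|\mathcal E|_{r/16}\lesssim\mu^4\lambda^{-\eps}s .
\]
Constant matrices have no divergence. So \eqref{e:Si} holds at $t_{i+1}$ with
\[
S_{i+1}:=S(t_{i+1})+2s\,\xi_j\otimes\xi_j=\bigl(S_i-S_i^j\,\xi_j\otimes\xi_j+\mathcal E\bigr)\circ\Phi_{t_{i+1}}^{-1}.
\]
By \eqref{e:flow}, $\Phi_{t_{i+1}}^{-1}$ maps $\St_{r/32}$ into $\St_{r/16}$. This proves \eqref{e:kill}, provided $c_1\le c/64$.

It remains to check \eqref{e:out0}--\eqref{e:outR} on $[t_i,t_{i+1}]$. By \eqref{e:harmless}, $\|U-u\|_0\le\delta^{1/2}$. We have $c/\Lambda\ge c\mu/\bar\lambda\ge2/\bar\lambda$. For $n\ge4/\eps$ we also have $(\Lambda r_i/2)^{-n}\le\lambda^{-2}\le\Lambda^{-1}$. Part (c) of the proposition therefore gives
\[
|w|_{2/\bar\lambda}\lesssim\mu\delta^{1/2},\qquad|\nabla w|_{1/\bar\lambda}\lesssim\mu\bar\lambda\delta^{1/2},\qquad|\RR w|_{1/\bar\lambda}\lesssim\frac{\mu^2\delta^{1/2}}{\bar\lambda}.
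\]
Since $|\chi'|\le1/\Theta$, the three estimates follow.

\subsection{Repeating the construction}
We perform $K$ rounds. Each round consists of $J$ consecutive waves, with $j=1,\dots,J$. In round $m\in\{0,\dots,K-1\}$ we take $s=s_m:=\lambda^{-m\eps/3}s_0$.

Suppose that at the start of round $m$ all the coefficients of $S_i$ are bounded by $s_m/2$. This is true for $m=0$. By \eqref{e:kill} they stay below $s_m$ throughout the round, so each step is admissible. Each coefficient is removed once during the round. At its end they are therefore all bounded by
\[
J\lambda^{-\eps/2}s_m\le s_{m+1}/2 .
\]
After $K$ rounds, at time $t_*:=t_{JK}$, the field $S_*:=S_{JK}$ satisfies, by \eqref{e:taudelta},
\[
|S_*|_{r_{JK}}\lesssim\lambda^{-5}\tau\delta\le\lambda^{-6}\delta^{1/2}.
\]

\subsection{The last interval}
Let $f:=\P\div S_*$ and $\eta(t):=\max\{0,1-(t-t_*)/\Theta\}$. On $[t_*,\tau]$ we define
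\[
\bar v:=u+\eta f,\qquad\bar R:=\eta'S_*+\eta\,(u\otimes f+f\otimes u)+\eta^2f\otimes f .
\]
This is an Euler--Reynolds flow. It continues the previous one, by \eqref{e:Si}, and $\bar v(\tau)=u(\tau)=v(\tau)$. The stress is supported in $[t_*,t_*+\Theta]$. The bounds \eqref{e:out0} and \eqref{e:out1} follow from \eqref{e:harmless} and \eqref{e:u}.

Since $u$ has zero average, $|u|_{1/\bar\lambda}\lesssim\mu L$. By \eqref{e:cauchy}, $|f|_{1/\bar\lambda}\lesssim\mu\lambda^{-5}\delta^{1/2}\le L$. Using $L\le1/\Theta$ and $\bar\lambda\le\lambda^2$, we conclude that
\[
|\bar R|_{1/\bar\lambda}\le C\,\frac{\mu^2\lambda^{-5}\delta^{1/2}}{\Theta}\le\frac{\delta^{1/2}}{\bar\lambda\,\Theta},
\]
which gives \eqref{e:outR}.

Altogether $\bar R$ is supported in $2JK+1\le\lambda^\eps$ intervals of length $\Theta$ with disjoint interiors. This proves Proposition \ref{p:iterate}, and with it Theorem \ref{t:main}. \qed

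\end{document}
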